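# On the Complemented Subspaces of $L_p$ with an Unconditional Basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $1<p<2$ the space $L_p$ has continuum many complemented subspaces, each with an unconditional basis, none of which is isomorphic to a subspace of another. For $2<p<\infty$ the same holds with quotients in place of subspaces. The examples are assembled from analogues of Rosenthal's space $X_p$ indexed by finite partially ordered sets, and we classify these analogues up to isomorphism. We also show that for $1<p<2$ the space $X_p\otimes X_p$ embeds in none of the spaces of Bourgain, Rosenthal and Schechtman.

## 0. Introduction

Rosenthal's space $X_p$ [R] is the starting point for the standard constructions of nonclassical complemented subspaces of $L_p$, $1<p<\infty$, $p\ne2$. Johnson and Odell [JO] showed that its infinite dimensional complemented subspaces with an unconditional basis fall into just four isomorphic types. Alspach [A1] showed that a complemented subspace of $X_p$ which is isomorphic to $X_p$ must contain a copy of a canonical form. Larger spaces are obtained by combining copies of $X_p$. Schechtman [S] found infinitely many types among the tensor powers of $X_p$, and Bourgain, Rosenthal and Schechtman [BRS] found $\aleph_1$ types among the spaces $R_p^\alpha$, $\alpha<\omega_1$, built by iterated independent sums. In [A2] Alspach classified the $R_p^\alpha$ and proved that none of them contains $X_p\otimes X_p$ complemented. See [KMS] for a recent extension of [BRS] to other function spaces.

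Both of these families are totally ordered by complemented embedding, and the ordinal index of [BRS] cannot distinguish more than $\aleph_1$ spaces. Our main result, Theorem 3.2, shows that the complemented subspaces with an unconditional basis are very far from forming such a scale. To each nonempty $A\subset\mathbb N$ we attach a complemented, translation invariant subspace $Y_p(A)$ of $L_p$ of the Cantor group, with an unconditional basis, so that for $1<p<2$
$$Y_p(A)\text{ is isomorphic to a subspace of }Y_p(B)\iff A\subset B .$$
For $p>2$ this holds with "quotient" in place of "subspace". The main step, Theorem 2.3, is in the spirit of [A1]: an arbitrary embedding forces a canonical configuration to appear in the range space. No projection onto the image is assumed.

We now fix some notation. Scalars are real, $1<p<\infty$, and $p'$ is the conjugate index. In a partially ordered set we put ${\downarrow}v=\{u:u\le v\}$, and we call a subset *hereditary* if it contains ${\downarrow}v$ whenever it contains $v$. For finite partially ordered sets we write $P\preceq Q$ if there is a map $\kappa:P\to Q$ such that
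$$\kappa(j)\le\kappa(i)\ \Longrightarrow\ j\le i .$$
Such a map is one-to-one and takes incomparable pairs to incomparable pairs. For a family of functions $(f_n)$ and a finite set $C$ of indices, $\operatorname{Av}_Cf=|C|^{-1}\sum_{n\in C}f_n$.

Unexplained terminology follows [LT]. Besides Khintchine's inequality and Ramsey's theorem we use two martingale inequalities, whose constants depend only on $p$. Burkholder's inequality [B], combined with Khintchine's, says that for an $\ell_2$-valued martingale difference sequence $(d_l)$ the norm of $\sum d_l$ in $L_p(\ell_2)$ is equivalent to $\|(\sum\|d_l\|_{\ell_2}^2)^{1/2}\|_p$. Stein's inequality [St] says that for $\sigma$-fields $\Sigma_1\subset\Sigma_2\subset\cdots$ and arbitrary $f_l\in L_p$,
$$\Big\|\Big(\sum|E(f_l\mid\Sigma_l)|^2\Big)^{1/2}\Big\|_p\le S_p\Big\|\Big(\sum|f_l|^2\Big)^{1/2}\Big\|_p .$$

## 1. Complemented subspaces of $L_p$ which are built from ordered sets

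This section constructs the spaces and establishes their bases and projections.

A *system* consists of a countable partially ordered set $V$, positive integers $m(v)$ for $v\in V$, and a family $\mathcal F$ of finite hereditary sets with union $V$. We require that every set in the closure $\overline{\mathcal F}$ of $\mathcal F$ in $\{0,1\}^V$ be finite. We refer to the system simply as $\mathcal F$.

Let $\Omega=\prod_{v\in V}\{-1,1\}^{m(v)}$, with its Haar measure $\mu$. Thus the coordinate $\omega_v$ consists of $m(v)$ independent signs. For $H\subset V$, let $E_H$ be the conditional expectation given $(\omega_v)_{v\in H}$. By independence $E_HE_{H'}=E_{H\cap H'}$. Write $(e_F)$ for the unit vectors of $\ell_2(\mathcal F)$ and define
$$Z_p(\mathcal F)=\Big\{z=\sum_{F\in\mathcal F}z_Fe_F\in L_p(\Omega;\ell_2(\mathcal F)):\ E_Fz_F=z_F\text{ for all }F\Big\}.$$
The norm is $\|z\|=\|(\sum_Fz_F^2)^{1/2}\|_p$.

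**Proposition 1.1.** *$Z_p(\mathcal F)$ has an unconditional basis, with constant depending only on $p$.*

*Proof.* List all the signs as $\epsilon_1,\epsilon_2,\dots$. For $F\in\mathcal F$ let $\mathcal H_F$ be the Haar system on the signs belonging to $F$. It consists of the constant $1$ and the functions $\epsilon_l1_D$, where $\epsilon_l$ belongs to $F$ and $D$ is an atom of the algebra generated by the earlier signs belonging to $F$. The vectors $he_F$, $h\in\mathcal H_F$, have dense span in $Z_p(\mathcal F)$.

The martingale differences of a finite sum $z=\sum c_{F,h}he_F$, relative to $(\epsilon_l)$, are obtained by collecting the terms with the same $l$. For fixed $F$ and $l$ the functions $h$ are disjointly supported. By Burkholder's inequality, $\|z\|$ is therefore equivalent to $\|(\sum c_{F,h}^2h^2)^{1/2}\|_p$. $\square$

Let $G=\Omega\times\{-1,1\}^{\mathcal F}$, and let $(r_F)$ be the coordinates of the second factor. Denote by $\Lambda(\mathcal F)$ the set of Walsh functions $r_F\chi$, where $F\in\mathcal F$ and $\chi$ is a product, possibly empty, of signs belonging to $F$. The use of Stein's inequality along the branches of a tree in the next proof comes from [BRS].

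**Proposition 1.2.** *Suppose that $V$ is partitioned into sets $V_1,\dots,V_w$ such that every $F\cap V_a$, $F\in\mathcal F$, is a chain. Then $Z_p(\mathcal F)$ is isomorphic to the closed span of $\Lambda(\mathcal F)$ in $L_p(G)$. The orthogonal projection onto this span is bounded on $L_p(G)$ by a constant depending only on $p$ and $w$. Consequently $Z_p(\mathcal F)^*$ is isomorphic to $Z_{p'}(\mathcal F)$.*

*Proof.* For $v\in V_a$ the set $V_a\cap{\downarrow}v$ is a finite chain. Written in increasing order it is a word in the alphabet $V_a$. For $u,v\in V_a$ we have $u\le v$ exactly when the word of $v$ extends that of $u$.

Fix a linear order on the alphabet, and consider the two lexicographic orders induced by it and by its reverse. In both, a word precedes its extensions. Then $u\le v$ if and only if $u$ precedes or equals $v$ in both orders. The set $F\cap V_a$ is empty or of the form $V_a\cap{\downarrow}v$ with $v\in V_a$. Hence it is the intersection of an initial segment of the first order with an initial segment of the second.

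Adjoining $V\setminus V_a$ to these segments, we obtain
$$F=H_1(F)\cap\dots\cap H_{2w}(F),$$
where for each $c$ the sets $H_c(F)$, $F\in\mathcal F$, are totally ordered by inclusion. Since $E_F=\prod_cE_{H_c(F)}$, Stein's inequality shows that $\Pi z=\sum(E_Fz_F)e_F$ has norm at most $S_p^{2w}$ on $L_p(\Omega;\ell_2(\mathcal F))$.

By Khintchine's inequality, $\Theta z=\sum r_Fz_F$ is an isomorphism of $L_p(\Omega;\ell_2(\mathcal F))$ into $L_p(G)$, and likewise for $p'$. It carries $Z_p(\mathcal F)$ onto the closed span of $\Lambda(\mathcal F)$. The orthogonal projection onto this span is $\Theta\Pi\Theta^*$, which is bounded on both $L_p$ and $L_{p'}$. This also gives the duality. $\square$

Now let $P$ be a nonempty finite partially ordered set and let $m\in\mathbb N$. Put
$$V(P,m)=\{(i,s):i\in P,\ s\in\mathbb N^{{\downarrow}i}\},\qquad m(v)=m\text{ for all }v.$$
Declare $(j,t)\le(i,s)$ if $j\le i$ and $t=s|_{{\downarrow}j}$. For $n\in\mathbb N^P$ let
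$$F_n=\{(i,n|_{{\downarrow}i}):i\in P\}.$$
These sets are distinct, hereditary and order isomorphic to $P$.

If $\mathcal I$ is a countable set of pairs $(P,m)$, let $V$ be the disjoint union of the sets $V(P,m)$, with elements of different pieces incomparable. Let $\mathcal F(\mathcal I)$ consist of all the corresponding sets $F_n$. A nonempty limit of such sets lies in one piece $V(P,m)$ and has at most $|P|$ elements, so this is a system. We write $Z_p(\mathcal I)$ for its space. If every $P$ occurring in $\mathcal I$ is a union of $w$ chains, then Proposition 1.2 applies: partition each $P$ into $w$ chains, and put $(i,s)$ in $V_a$ when $i$ lies in the $a$th chain.

Within the piece $(P,m)$ we single out some vectors. Let $d=|P|$ and $N=2^m$, and set
$$\Gamma_n=\{\omega:\omega_v=(1,\dots,1)\text{ for all }v\in F_n\},\qquad \phi_n=N^d1_{\Gamma_n},\qquad x_n=\phi_n^{1/2}e_{F_n}.$$
Note that $E\phi_n=1$. Let $X_p(P,m)$ be the closed span of the $x_n$. It is isometrically a subspace of $Z_p(\mathcal I)$ whenever $(P,m)\in\mathcal I$.

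**Remark 1.3.** If $P$ is a point, the $x_n$ are equivalent to independent symmetric three-valued random variables, and as $m$ varies they span $X_p$. An antichain gives products of such variables, as in [S]. A chain gives iterated independent sums, as in [BRS]. What matters below is that the norm of the projection is controlled by the number of chains, however large $P$ is.

## 2. Spaces $Z_p(\mathcal F)$ which contain $X_p(P,m)$

Here we show that $Z_p(\mathcal F)$ can contain the spaces $X_p(P,m)$ uniformly in $m$ only if $P\preceq F$ for some $F\in\mathcal F$. Throughout the section $1<p<2$ and $\rho=p/2$.

For a nonnegative function $f$ on a probability space let $\Phi(f)=Ef^\rho$. Since $\rho<1$, the functional $\Phi$ is increasing, subadditive and concave, and $\Phi(f)\le\Phi(E_Hf)$. For finitely supported $a_n\ge0$ and any signs,
$$\Big\|\sum\pm\sqrt{a_n}\,x_n\Big\|^p=\Phi\Big(\sum a_n\phi_n\Big).$$

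Write $\le_P$ for the order of $P$, and label $P$ as $\{1,\dots,d\}$ so that $j\le_Pi$ implies $j\le i$. Put $J_i=P\setminus{\downarrow}i$. Thus $J_i$ contains every $j>i$. We need only two estimates on the $\phi_n$.

**Lemma 2.1.** *Let $C=C_1\times\dots\times C_d$ be a product of nonempty finite subsets of $\mathbb N$.*

a) *If $|C_j|=N$ for all $j$, then $\Phi(\operatorname{Av}_C\phi)\ge2^{-d}$.*

b) *If $|C_i|=1$ and $|C_j|=N$ for all $j<_Pi$, then $\Phi(\operatorname{Av}_C\phi)\le N^{\rho-1}$.*

*Proof.* Let $f=\operatorname{Av}_C\phi$, so that $Ef=1$.

In case a), $f=\sum_{n\in C}1_{\Gamma_n}$ is integer valued. We have $\mu(\Gamma_n\cap\Gamma_{n'})=N^{-2d+|F_n\cap F_{n'}|}$, and $|F_n\cap F_{n'}|$ is at most the number of $j$ with $n_j=n'_j$. Hence
$$Ef^2\le N^{-2d}\big(N\cdot N+N(N-1)\big)^d\le2^d .$$
It follows that $\Phi(f)\ge\mu(f>0)\ge(Ef)^2/Ef^2\ge2^{-d}$.

In case b), let $k=|{\downarrow}i|$. There are $N^{k-1}$ restrictions $n|_{{\downarrow}i}$ with $n\in C$. All the $\Gamma_n$ with a given restriction lie in one set of measure $N^{-k}$. Thus $\mu(f>0)\le1/N$, and Hölder's inequality gives $\Phi(f)\le(Ef)^\rho\mu(f>0)^{1-\rho}\le N^{\rho-1}$. $\square$

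In b) the sets $C_j$, $j\in J_i$, may be arbitrarily large. The reason is that $F_n$ has an element which changes with $n_i$ but with no $n_j$, $j\in J_i$. We shall find similar elements in the range of any good embedding. They are located by the following gliding hump lemma. For $M\subset\mathbb N$, let $[M]^d$ denote the set of strictly increasing $d$-tuples from $M$.

**Lemma 2.2.** *Let $\mathcal F$ be a system, let $\nu_n$, $n\in[\mathbb N]^d$, be positive measures on $\mathcal F$ of uniformly bounded mass, and let $\delta>0$. There are an infinite set $M\subset\mathbb N$ and pairwise disjoint finite subsets $W_0$ and $W_b$, $b\in M$, of $V$ such that*
$$\nu_n\{F:F\not\subset W_0\cup W_{n_1}\cup\dots\cup W_{n_d}\}<\delta\qquad\text{for all }n\in[M]^d .$$

*Proof.* Regard the $\nu_n$ as measures on the compact space $\overline{\mathcal F}$. Fix a free ultrafilter on $\mathbb N$. For increasing tuples $s$ of length less than $d$, including the empty tuple, define $\nu_s$ by downward induction as the weak* limit in $b$ of $\nu_{(s,b)}$ along the ultrafilter. Let $\eta=\delta/(2d+1)$.

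We choose finite sets $U_0\subset U_1\subset\cdots$ in $V$ and integers $b_1<b_2<\cdots$, in the order $U_0,b_1,U_1,b_2,\dots$. For each $t\ge0$ and each increasing tuple $s$ from $\{b_1,\dots,b_t\}$ of length at most $d$, we require:

1. $\nu_s\{F:F\not\subset U_t\}<\eta$.
2. If $s$ has length less than $d$, then $\nu_{(s,b_{t+1})}(\mathcal A)<\nu_s(\mathcal A)+\eta$ for every $\mathcal A\subset\overline{\mathcal F}$ defined by a condition on $F\cap U_t$.

The first requirement can be met because all members of $\overline{\mathcal F}$ are finite. The second can be met because it concerns finitely many clopen sets.

Put $W_0=U_0$, $W_{b_t}=U_t\setminus U_{t-1}$ and $M=\{b_1,b_2,\dots\}$. For a tuple $s$ from $M$ let $W(s)=W_0\cup\bigcup_{b\in s}W_b$ and $\gamma(s)=\nu_s\{F:F\not\subset W(s)\}$. Then $\gamma(\emptyset)<\eta$. If $F\subset U_{t+1}$ and $F\cap U_t\subset W(s)$, then $F\subset W(s,b_{t+1})$. So 1 and 2 give $\gamma(s,b_{t+1})<\gamma(s)+2\eta$, and the lemma follows by induction on the length. $\square$

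**Theorem 2.3.** *Let $1<p<2$, let $P$ have $d$ elements, and let $\mathcal F$ be a system such that $P\not\preceq F$ for every $F\in\mathcal F$. Then every isomorphism $T$ from $X_p(P,m)$ into $Z_p(\mathcal F)$ satisfies*
$$\|T\|\,\|T^{-1}\|\ge6^{-d}\,2^{m(1/p-1/2)}.$$

*Proof.* Assume $\|T^{-1}\|=1$ and let $K=3\|T\|^p$. From now on $V$, $\Omega$ and $E_H$ refer to the system $\mathcal F$. Put
$$g_{n,F}=(Tx_n)_F^2,\qquad\psi_n=\sum_{F\in\mathcal F}g_{n,F}.$$
The function $g_{n,F}$ depends only on the coordinates in $F$.

For vectors $y_n$ in a Hilbert space and random signs,
$$E_\pm\Big\|\sum\pm y_n\Big\|^p\le\Big(\sum\|y_n\|^2\Big)^{p/2}\le3E_\pm\Big\|\sum\pm y_n\Big\|^p .$$
Take $y_n=\sqrt{a_n}\,(Tx_n)(\omega)$ and integrate in $\omega$. For finitely supported $a_n\ge0$ this gives
$$\Phi\Big(\sum a_n\phi_n\Big)\le\Phi\Big(\sum a_n\psi_n\Big)\le K\,\Phi\Big(\sum a_n\phi_n\Big).\tag{1}$$
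In particular $\Phi(\psi_n)\le K$. Fix $\varepsilon>0$.

We first truncate the $\psi_n$. The functions $\psi_n^\rho$ are uniformly integrable, by the argument of Kadec and Pełczyński [KP]. Indeed, otherwise there are $\eta>0$, indices $n^l$, and sets $D_l$ with $\mu(D_l)\to0$ and $\int_{D_l}\psi_{n^l}^\rho>\eta$. After passing to a subsequence and removing from each $D_l$ the later sets, we may assume that the $D_l$ are disjoint. Then (1) gives $k\eta\le\Phi(\sum_{l\le k}\psi_{n^l})\le Kk^\rho$ for all $k$, which is impossible. So there is an $L$ such that
$$\Phi\big((\psi_n-L)_+\big)\le\varepsilon\qquad\text{for all }n.$$

Next we localize the sets $F$ which contribute to $\psi_n$. Define $\nu_n\{F\}=\int_{\{\psi_n>0\}}g_{n,F}\,\psi_n^{\rho-1}\,d\mu$. The mass of $\nu_n$ is $\Phi(\psi_n)\le K$. By Hölder's inequality, for $\mathcal A\subset\mathcal F$,
$$\Phi\Big(\sum_{F\in\mathcal A}g_{n,F}\Big)\le\nu_n(\mathcal A)^\rho K^{1-\rho}.$$
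Lemma 2.2 therefore gives $M$, $W_0$ and $(W_b)_{b\in M}$ such that, with $W(n)=W_0\cup W_{n_1}\cup\dots\cup W_{n_d}$,
$$\Phi\Big(\sum_{F\not\subset W(n)}g_{n,F}\Big)\le\varepsilon\qquad\text{for all }n\in[M]^d .$$

Now we use the hypothesis on $\mathcal F$. Fix $n\in[M]^d$. Call $v\in V$ an *$i$-witness* for $n$ if
$$v\in W_{n_i}\qquad\text{and}\qquad{\downarrow}v\cap W_{n_j}=\emptyset\ \text{ for all }j\in J_i .$$
Suppose that some $F\in\mathcal F$ contained an $i$-witness $\kappa(i)$ for every $i\in P$. If $\kappa(j)\le\kappa(i)$, then ${\downarrow}\kappa(i)$ meets $W_{n_j}$, and so $j\le_Pi$. This would mean that $P\preceq F$.

Thus every $F\in\mathcal F$ with $F\subset W(n)$ belongs to at least one of the families
$$\mathcal F_n^i=\{F\in\mathcal F:F\subset W(n)\text{ and }F\text{ contains no }i\text{-witness for }n\}.$$
Let $u_n^i=\min\{L,\sum_{F\in\mathcal F_n^i}g_{n,F}\}$. Since $t\mapsto\min\{L,t\}$ is increasing and subadditive,
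$$0\le u_n^i\le\psi_n,\qquad\psi_n\le\sum_{i=1}^du_n^i+\theta_n,\quad\text{where }\theta_n\ge0\text{ and }\Phi(\theta_n)\le2\varepsilon.\tag{2}$$
The function $u_n^i$ depends only on the coordinates in $V_n^i=\bigcup\mathcal F_n^i$. This is a hereditary subset of $W(n)$ containing no $i$-witness for $n$.

Let $R\ge N$ be an integer. We choose successive sets $B_1<\dots<B_d$ in $M$, each with $R$ elements, so that the following holds. Put
$$B=B_1\times\dots\times B_d,\qquad H_i=W_0\cup\bigcup_{j<i}\,\bigcup_{b\in B_j}W_b,\qquad h_n^i=E_{H_i}u_n^i .$$
Then
$$\|h_n^i-h_{n'}^i\|_\infty\le\varepsilon\quad\text{whenever }n,n'\in B\text{ and }n_j=n'_j\text{ for all }j<i.\tag{3}$$

To make this choice, suppose that we have $B_1,\dots,B_{i-1}$ and an infinite set $M_{i-1}\subset M$ lying beyond them, where $M_0=M$. The set $H_i$ is then determined, and it is finite. For $t\in[M_{i-1}]^{d-i+1}$ consider the list of functions $E_{H_i}u^i_{(s,t)}$, $s\in B_1\times\dots\times B_{i-1}$. These lists range over a bounded subset of a finite dimensional space. By Ramsey's theorem there is an infinite subset of $M_{i-1}$ on whose tuples $t$ the lists differ by at most $\varepsilon$ in the sup norm. Let $B_i$ consist of its first $R$ elements and $M_i$ of the rest. This gives (3).

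We claim that for $n,n'\in B$,
$$E\big[(u_n^i-h_n^i)(u_{n'}^i-h_{n'}^i)\big]=0\quad\text{whenever }n_j\ne n'_j\text{ for all }j\in J_i.\tag{4}$$
It suffices to show that $V_n^i\cap V_{n'}^i\subset H_i$, for then $u_n^i$ and $u_{n'}^i$ are conditionally independent given the coordinates in $H_i$.

Suppose that $v$ lies in the intersection but not in $H_i$. Then $v\in W_{n_k}$ for some $k\ge i$. If $k>i$, then $k\in J_i$. If $k=i$, we use the fact that $v$ is not an $i$-witness for $n$. In either case there are $j\in J_i$ and $v'\le v$ with $v'\in W_{n_j}$. Since $V_{n'}^i$ is hereditary, $v'\in W(n')$. The sets $W_b$ are disjoint and so are $B_1,\dots,B_d$. Hence $n_j=n'_j$, a contradiction. This proves (4).

Finally, choose $N$-element sets $C_j\subset B_j$ uniformly and independently at random. Let $C=C_1\times\dots\times C_d$, and write $\mathbf E$ for the mean over this choice. By Lemma 2.1 a), (1) and (2),
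$$2^{-d}\le\sum_{i=1}^d\mathbf E\,\Phi(\operatorname{Av}_Cu^i)+2N^d\varepsilon.\tag{5}$$

Fix $i$. Let $C^i$ be the product set whose $j$th factor is $C_j$ for $j<_Pi$, is $\{\min B_i\}$ for $j=i$, and is $B_j$ for $j\in J_i$. By (3), replacing $C_i$ by $\{\min B_i\}$ changes $\operatorname{Av}_Ch^i$ by at most $\varepsilon$ at each point. The mean of the resulting function over the choice of the $C_j$, $j\in J_i$, is $\operatorname{Av}_{C^i}h^i$. Two applications of Jensen's inequality now give
$$\mathbf E\,\Phi(\operatorname{Av}_Cu^i)\le\mathbf E\,\Phi(\operatorname{Av}_Ch^i)\le\mathbf E\,\Phi(\operatorname{Av}_{C^i}h^i)+\varepsilon^\rho .$$

The proportion of pairs $(n,n')\in C^i\times C^i$ with $n_j=n'_j$ for some $j\in J_i$ is at most $d/R$. Since $|u_n^i-h_n^i|\le L$, it follows from (4) that
$$\|\operatorname{Av}_{C^i}(u^i-h^i)\|_2^2\le dL^2/R .$$
Using $u_n^i\le\psi_n$, then (1) and Lemma 2.1 b), we get
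$$\Phi(\operatorname{Av}_{C^i}h^i)\le\Phi(\operatorname{Av}_{C^i}\psi)+(dL^2/R)^{\rho/2}\le KN^{\rho-1}+(dL^2/R)^{\rho/2}.$$
Substitution in (5) yields
$$2^{-d}\le d\big[KN^{\rho-1}+(dL^2/R)^{\rho/2}+\varepsilon^\rho\big]+2N^d\varepsilon .$$
The number $L$ does not depend on $R$. Let $R\to\infty$ and then $\varepsilon\to0$. We obtain
$$\|T\|^p\ge\frac{N^{1-\rho}}{3d\,2^d}\ge6^{-d}N^{1-\rho},$$
and the theorem follows because $N=2^m$. $\square$

## 3. Complemented subspaces of $L_p$ which are mutually incomparable

We now combine the two preceding sections. Theorem 2.3 calls for ordered sets which are incomparable under $\preceq$, and Proposition 1.2 calls for a bound on the number of chains. Both needs are met by the paths with a fork at each end, a standard infinite antichain of graphs (see [D]).

**Lemma 3.1.** *There are partially ordered sets $P_k$, $k\in\mathbb N$, with $|P_k|=k+5$, such that each is a union of two chains and $P_k\preceq P_l$ only if $k=l$.*

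*Proof.* Order $\{1,\dots,k+3\}$ by placing $i$ strictly below $j$ when $j\ge i+2$. Replace each of the elements $1$ and $k+3$ by a two-element chain, both members of which inherit its relations to the other elements. Call the result $P_k$. The elements coming from odd integers form a chain, and so do those coming from even integers.

Join two elements of $P_k$ by an edge if they are incomparable. The resulting graph is the path $2,3,\dots,k+2$ with two leaves attached at each end. It is a tree with exactly two vertices of degree three, at distance $k$, and all other degrees are smaller. A map showing that $P_k\preceq P_l$ is one-to-one and preserves edges. It must carry the path between the two vertices of degree three in the first tree onto the corresponding path in the second. Hence $k=l$. $\square$

**Theorem 3.2.** *There are pairwise disjoint sets $\Lambda_1,\Lambda_2,\dots$ of Walsh functions on the Cantor group with the following properties. For nonempty $A\subset\mathbb N$, let $Y_p(A)$ be the closed span of $\bigcup_{k\in A}\Lambda_k$ in $L_p$.*

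a) *For $1<p<\infty$, the space $Y_p(A)$ has an unconditional basis and is complemented in $L_p$ by the orthogonal projection. The constants depend only on $p$.*

b) *For $1<p<2$, $Y_p(A)$ is isomorphic to a subspace of $Y_p(B)$ if and only if $A\subset B$.*

c) *For $2<p<\infty$, $Y_p(A)$ is isomorphic to a quotient of $Y_p(B)$ if and only if $A\subset B$.*

*Proof.* Let $\mathcal I_A=\{(P_k,m):k\in A,\ m\in\mathbb N\}$. The group $G$ attached to $\mathcal F(\mathcal I_{\mathbb N})$ is the Cantor group, and the group attached to $\mathcal F(\mathcal I_A)$ is a factor of it. Put $\Lambda_k=\Lambda(\mathcal F(\mathcal I_{\{k\}}))$.

By Proposition 1.2 with $w=2$, the space $Y_p(A)$ is isomorphic to $Z_p(\mathcal I_A)$ and its dual is isomorphic to $Y_{p'}(A)$. The orthogonal projection onto $Y_p(A)$ is the conditional expectation onto the factor followed by the projection of Proposition 1.2. Together with Proposition 1.1 this proves a). It also shows that $Y_p(A)$ is a complemented subspace of $Y_p(B)$ when $A\subset B$.

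Let $p<2$ and $k\in A\setminus B$. Each $F\in\mathcal F(\mathcal I_B)$ is order isomorphic to some $P_l$ with $l\ne k$, so $P_k\not\preceq F$. An isomorphism $T$ from $Z_p(\mathcal I_A)$ into $Z_p(\mathcal I_B)$ would restrict to every $X_p(P_k,m)$. Theorem 2.3 would then give
$$\|T\|\,\|T^{-1}\|\ge6^{-k-5}\,2^{m(1/p-1/2)}\qquad\text{for all }m,$$
which is impossible. This proves b), and c) follows by duality. $\square$

**Corollary 3.3.** *For $1<p<\infty$, $p\ne2$, the complemented subspaces of $L_p$ with an unconditional basis have exactly $2^{\aleph_0}$ isomorphic types. There are $2^{\aleph_0}$ such spaces none of which is isomorphic to a subspace (if $p<2$) or a quotient (if $p>2$) of another.*

*Proof.* None of the sets $\{2k:k\in S\}\cup\{2k-1:k\notin S\}$, $S\subset\mathbb N$, contains another, so Theorem 3.2 applies. On the other hand, $L_p$ has only $2^{\aleph_0}$ closed subspaces. $\square$

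The spaces coming from a single ordered set can be classified completely. Write $Z_p(P)$ for $Z_p(\{(P,m):m\in\mathbb N\})$. By Proposition 1.2 it is isomorphic to a complemented subspace of $L_p$.

**Theorem 3.4.** *Let $p\ne2$ and let $P$ and $Q$ be nonempty finite partially ordered sets. The following are equivalent.*

1. $P\preceq Q$.
2. *$Z_p(P)$ is isomorphic to a complemented subspace of $Z_p(Q)$.*
3. *$Z_p(P)$ is isomorphic to a subspace (if $p<2$) or a quotient (if $p>2$) of $Z_p(Q)$.*

*Moreover, $Z_p(P)$ and $Z_p(Q)$ are isomorphic if and only if $P$ and $Q$ are order isomorphic.*

*Proof.* Clearly 2 implies 3, and 3 implies 1 by Theorem 2.3 and duality.

Suppose that $\kappa$ shows $P\preceq Q$. Choose injections $c_i:\mathbb N^{{\downarrow}i}\to\mathbb N$. For $n\in\mathbb N^P$ define $\tilde n\in\mathbb N^Q$ by $\tilde n_{\kappa(i)}=c_i(n|_{{\downarrow}i})$, with all other coordinates equal to $1$. Since $\kappa(j)\le\kappa(i)$ implies ${\downarrow}j\subset{\downarrow}i$, the restrictions $n|_{{\downarrow}i}$ and $\tilde n|_{{\downarrow}\kappa(i)}$ determine each other. Thus
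$$\iota(i,n|_{{\downarrow}i})=(\kappa(i),\tilde n|_{{\downarrow}\kappa(i)})$$
defines an injection of $V(P,m)$ into $V(Q,m)$ for each $m$.

If $V'$ is the union of the ranges, then $F_{\tilde n}\cap V'=\iota(F_n)$. So $Z_p(P)$ is isometric to the space of those $z\in Z_p(Q)$ which depend only on $V'$ and have $z_F=0$ unless $F$ is one of the sets $F_{\tilde n}$. Deleting the other components and applying $E_{V'}$ is a contractive projection onto this space. Hence 1 implies 2.

If $Z_p(P)$ and $Z_p(Q)$ are isomorphic, then $P\preceq Q\preceq P$. The two maps are bijections with order preserving inverses. So $P$ and $Q$ have equally many comparable pairs, and both maps are order isomorphisms. The converse is clear. $\square$

The estimate in Theorem 2.3 also lets us replace inclusion by inclusion modulo finite sets. For infinite $A\subset\mathbb N$ let $U_p(A)=Z_p(\{(P_k,k^2):k\in A\})$. Again this space has an unconditional basis and is isomorphic to a complemented subspace of $L_p$.

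**Proposition 3.5.** *For $p<2$, $U_p(A)$ embeds in $U_p(B)$ if and only if $A\setminus B$ is finite. For $p\ne2$, the two spaces are isomorphic if and only if $A\triangle B$ is finite.*

*Proof.* By duality we may assume $p<2$. If $A\setminus B$ is infinite, Theorem 2.3 rules out an embedding, because $6^{-k-5}2^{k^2(1/p-1/2)}\to\infty$.

For a single pair $(P,m)$, each component $z_F$ is constant on each of $N^d$ atoms of equal measure. Hence $|z_F|\le N^dE|z_F|$, and
$$\|z\|_{L_2(\ell_2)}\le N^d\Big(\sum_F(E|z_F|)^2\Big)^{1/2}\le N^d\|z\|_{L_p(\ell_2)}.$$
So each $k\in A$ contributes to $U_p(A)$ a complemented summand isomorphic to $\ell_2$. Changing $A$ by a finite set therefore does not change the isomorphic type, and both assertions follow. $\square$

By the zero-one law, a real Borel function of $A$ which depends only on the isomorphic type of $U_p(A)$ is constant almost everywhere. Each type occurs for only countably many $A$, so no such function is a complete invariant.

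We turn last to the spaces $R_p^\alpha$ (see [BRS] or [A2, Section 1]). The space $R_p^0$ consists of the constants. The space $R_p^{\alpha+1}$ consists of the functions $f+\epsilon g$, where $f,g\in R_p^\alpha$ and $\epsilon$ is a new independent sign. At a limit ordinal one takes the closed span of independent copies of the earlier spaces.

We realize $X_p$ as the closed span of independent symmetric $\{-1,0,1\}$-valued variables $f_{m,j}$, $m,j\in\mathbb N$, with $E|f_{m,j}|=2^{-m}$ [R]. Then $X_p\otimes X_p$ is the closed span of the products $f_{m,j}(s)f_{m',j'}(t)$. It is complemented in $L_p$ [S].

**Theorem 3.6.** *For $1<p<2$, the space $X_p\otimes X_p$ contains no isomorph of $L_p$, and it is not isomorphic to a subspace of $R_p^\alpha$ for any $\alpha<\omega_1$.*

*Proof.* By Khintchine's inequality in each variable, the norm of a linear combination of the products is equivalent to the $L_p$ norm of its square function. This has two consequences. First, $X_p\otimes X_p$ embeds in $Z_p(\mathcal F)$ for a system in which every $F$ has two elements. Since $L_p$ contains $Z_p(P)$ for a three-element $P$, Theorem 2.3 gives the first assertion. Second, if $P$ is the two-element antichain, then $X_p\otimes X_p$ contains the spaces $X_p(P,m)$ uniformly in $m$. By Theorem 2.3 it remains only to embed $R_p^\alpha$ in $Z_p(\mathcal F)$ for a system whose members are chains.

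Let $V^0=\emptyset$. Obtain $V^{\alpha+1}$ from $V^\alpha$ by adding a new least element, and take the disjoint union of the earlier sets at limit ordinals. Attach one sign to each element. By induction, every ${\downarrow}v$ is a chain, every chain is finite, and $R_p^\alpha$ is isometric to the closed span of the Walsh functions indexed by the chains of $V^\alpha$. A limit of chains is a chain, so $\mathcal F=\{\emptyset\}\cup\{{\downarrow}v:v\in V^\alpha\}$ is a system.

Enumerate $V^\alpha$ so that each element follows its predecessors. For $f\in R_p^\alpha$, the martingale difference $d_vf$ at $v$ depends only on ${\downarrow}v$. By Burkholder's inequality,
$$f\mapsto(Ef)e_\emptyset+\sum_v(d_vf)e_{{\downarrow}v}$$
is an isomorphism into $Z_p(\mathcal F)$. $\square$

Thus for $p<2$ the word "complemented" can be removed from the theorem of [A2] quoted in the introduction.

**Remark 3.7.** Theorems 2.3 and 3.6 fail for $p>2$. In that range $X_p\otimes X_p$ embeds in $(\sum\ell_2)_p$, and hence in $R_p^{\omega2}$; see [A2, Proposition 1.3 and Theorem 2.4]. Our argument does not decide whether, for $p>2$, there are continuum many complemented subspaces of $L_p$ none of which embeds in another.
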